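# A symmetric monoidal algebraic model for rational G-spectra for every compact Lie group

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Greenlees conjectured that, for every compact Lie group $G$, rational $G$-spectra are modelled by the differential objects of an abelian category whose injective dimension is the rank of $G$ (see [GS, §1]). The best previous results I know are these.

* Barnes [B1] constructed a monoidal model structure on the model for $SO(2)$ from its dualisable objects, and conjectured that the same can be done for all tori.
* Symmetric monoidal equivalences are known for $SO(2)$ [BGKS] and for finite groups [K1].
* For tori, Greenlees and Shipley [GS] proved a Quillen equivalence, leaving its monoidal refinement open. Greenlees [G2] computed the injective dimension.
* Models are known for $O(2)$ [B2], for $SO(3)$ [K2], and for the toral part of any group [BGK]. Greenlees has treated further small groups, including the subgroups of $SU(3)$ and, in 2026, of $Sp(2)$; see [G3].

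We treat all compact Lie groups, including the monoidal structure.

Call a symmetric monoidal abelian category $\mathcal A$ *graded* if it has a symmetric monoidal functor from graded $\mathbb Q$-vector spaces, and let $\sigma$ be the image of $\mathbb Q$ in degree 1. Let $d\mathcal A$ be the category of objects $M$ with a differential $M\to\sigma\otimes M$. Write $\mathcal C$ for the $\infty$-category of genuine rational $G$-spectra. For a closed subgroup $K$, let $T_K$ be a maximal torus of the centraliser $C_G(K)$.

**Theorem.** *Let $G$ be a compact Lie group of rank $r$. There is a graded, closed symmetric monoidal Grothendieck abelian category $\mathcal A=\mathcal A(G)$ with the following properties.*

**(A)** *Dualisable objects generate $\mathcal A$. The category $d\mathcal A$ has a symmetric monoidal model structure satisfying the monoid axiom. The weak equivalences are the homology isomorphisms, and the generating cofibrations are the maps $S^{n-1}\otimes P\to D^n\otimes P$ with $P$ dualisable.*

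**(B)** *The underlying symmetric monoidal $\infty$-category of $d\mathcal A$ is equivalent to $\mathcal C$. Write $\pi:\mathcal C\to\mathcal A$ for the resulting homology functor.*

**(C)** *There are exact, colimit-preserving, symmetric monoidal, jointly faithful functors $\beta_K$ from $\mathcal A$ to graded $H^*(BT_K)$-modules. For finite $X$ they satisfy $\beta_K\pi X\cong\pi_*(\Phi^KX)^{hT_K}$.*

**(D)** *$\mathcal A$ is locally coherent, of injective dimension exactly $r$. For all $X,Y$ there is a convergent Adams spectral sequence $\operatorname{Ext}^{s,t}_{\mathcal A}(\pi X,\pi Y)\Rightarrow[X,Y]^G_{t-s}$, with $0\le s\le r$.*

**(E)** *If $G$ is a torus, $\mathcal A$ is symmetric monoidally equivalent to Greenlees's standard model, compatibly with the homology functors.*

Parts (A) and (E) give the model structure conjectured by Barnes. Parts (B) and (D) prove Greenlees's conjecture in the form stated above. Part (B) also identifies $E_1$- and (naive) $E_\infty$-algebras and their modules on the two sides.

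Our $\mathcal A$ is a category of sheaves on a small exact category. Beyond tori, I do not give the explicit presentation by gluing data over the space of subgroups that Greenlees's programme also seeks. Nor do I compare $\mathcal A$ with the existing case-by-case models.

**Method.** We use Hodge theory on the varieties $G_{\mathbb C}/K_{\mathbb C}$ to give $\mathcal C$ a second grading, by weight. Smooth projective $G_{\mathbb C}$-varieties supply pure generators. Complex bordism then shows that the graded category is a derived category.

The weight splitting is due to Cirici and Horel [CH]. Graded versions of Borel-equivariant categories appear in [SVW]. The use of pure objects and bordism is inspired by the Chow $t$-structure [BKWX] and by [HP]. The model-category argument is Barnes's.

## 2. Equivariant preliminaries

Everything is rational and all subgroups are closed. We often induct over subgroups, which satisfy the descending chain condition. A $G$-spectrum is *finite* if it is compact, equivalently dualisable. Its dual is $X^\vee$.

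Write $\phi^KX$ for the underlying homotopy groups of the geometric fixed points $\Phi^KX$. The functors $\phi^K$ jointly detect equivalences. We say $K$ is *cotoral* in $L$ if $K$ is normal and $L/K$ is a torus. Let $w_K$ be the rank of $W_GK=N_G(K)/K$. The map of identity components $C_G(K)^e\to(W_GK)^e$ is onto, so $T_K$ maps onto a maximal torus of $W_GK$.

For a torus $S\le C_G(K)$ and finite $X$, put
$$b_{K,S}(X)=\pi_*(\Phi^KX)^{hS},\qquad b_K=b_{K,T_K}.$$
Up to isomorphism, $b_K$ depends only on the conjugacy class of $K$. Let $S'\le S$ be a subtorus, and let $\mathcal E$ be the multiplicative set generated by the classes in $H^2(BS)$ that restrict nontrivially to $S'$. The localisation theorem gives a natural isomorphism
$$\mathcal E^{-1}b_{K,S}\cong\mathcal E^{-1}b_{KS',S}.\tag{1}$$

**Lemma 2.1.** *Fix $H\le G$ and a finite diagram of finite $G$-spectra in the homotopy category. There are finitely many proper subgroups $H_i<H$ with the following property. If $K\le H$ is not $H$-subconjugate to any $H_i$, then $C_G(K)=C_G(H)$, and $b_K$ and $b_H$ take the diagram to isomorphic diagrams.*

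*Proof.* Write each object as the image of an idempotent on $S^{-V}\wedge X$, with $X$ a finite based $G$-complex. For one large $V$, all the maps and idempotents are rational multiples of maps of spaces. These complexes, the representation $V$, and $G$ under conjugation have finitely many $H$-orbit types. Let the $H_i$ represent the proper isotropy groups. For $K$ as stated, each of these spaces has the same $K$-fixed and $H$-fixed points. ∎

### Reduction to abelian groups

The rational Burnside ring of $L$ is the ring of locally constant functions on the profinite space of conjugacy classes of subgroups with finite Weyl group. The value $e(K)=\deg\Phi^Ke$ is unchanged along cotoral inclusions, and every subgroup is cotoral in one with finite Weyl group. These results are due to tom Dieck; see [LMS, Chapter V].

Let $S^0_{(L)}$ be the $L$-sphere localised at the maximal ideal $\{e:e(L)=0\}$. Then $\phi^KS^0_{(L)}$ is $\mathbb Q$ if $K$ is cotoral in $L$, and is zero otherwise.

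Given $L\le G$, write $L'=[L,L]$ and $A=L/L'$. Note that $\dim A\le r$. Every cotoral subgroup of $L$ contains $L'$, so
$$\pi_*^L(S^0_{(L)}\wedge X)\cong\pi_*^A(\Psi^LX),\qquad\text{where }\Psi^LX=S^0_{(A)}\wedge\Phi^{L'}X .$$

**Lemma 2.2.** *The map $\pi_*^GX\to\prod_L\pi_*^A\Psi^LX$ is injective, where $L$ runs over subgroups with finite Weyl group.*

*Proof.* Let $x$ be in the kernel. For each $L$ there is $e$ with $e(L)\ne0$ and $e\cdot\operatorname{res}_Lx=0$. Then $\operatorname{tr}_L^G(e)\,x=0$, and $\operatorname{tr}_L^G(e)$ has value $|W_GL|\,e(L)\neq0$ at $L$. So the annihilator of $x$ lies in no maximal ideal of the Burnside ring. ∎

Call a map a *ghost* if it induces zero on $\pi_*(\Phi^K-)_{hT_K}$ for every $K$. By duality, a map $f$ of finite spectra is a ghost exactly when all $b_K(f^\vee)$ vanish.

**Lemma 2.3.** *A composite $X\to Y$ of $r+1$ ghosts is zero on $\pi_*^G$. If $\phi^KY=0$ whenever $w_K=r$, then $r$ ghosts suffice.*

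*Proof.* By Lemma 2.2 we may fix $L$ with finite Weyl group and work with $\pi_*^A\Psi^L$. Filter the $A$-sphere by the universal spaces for the families of subgroups of dimension at most $d$, for $0\le d\le\dim A$. The $d$th layer is $\bigvee_{\dim B=d}E\langle B\rangle$, where $E\langle B\rangle$ is the cofibre of $E[\subsetneq B]_+\to E[\subseteq B]_+$. For tori this is in [G1, §12]. It follows for $A$ by restriction from a torus containing $A$.

By the Adams isomorphism, $\pi_*^A(E\langle B\rangle\wedge-)$ is a shift of $\pi_*(\Phi^B-)_{hA/B}$. So $\pi_*^A\Psi^LX$ has a natural increasing filtration whose $d$th quotient is a subquotient of a shift of
$$\bigoplus_K\pi_*(\Phi^KX)_{hL/K}.$$
Here $K$ runs over the cotoral subgroups of $L$ of codimension $\dim A-d$.

Since $W_GL$ is finite, $L/K$ is a maximal torus of $W_GK$. Hence $w_K=\dim A-d$, and each summand is a natural quotient of $\pi_*(\Phi^KX)_{hT_K}$. A ghost therefore lowers filtration, which proves the first claim. A composite of $r$ ghosts lands in filtration $\dim A-r$. This is zero or involves only subgroups with $w_K=r$. ∎

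### Good spectra

We use these standard properties of homotopical complex bordism $MU_G$ [M].

* It is a commutative ring $G$-spectrum with Thom isomorphisms for complex $G$-bundles.
* It restricts to $MU_L$, and there is a unital inflation map $MU_A\to\Phi^{L'}MU_L$.
* It is a filtered colimit of spectra $S^{-V}\wedge\operatorname{Th}(\gamma)$, where $\gamma$ is the tautological bundle on the Grassmannian $\operatorname{Gr}_{\dim V}(V\oplus V')$. The unit is the inclusion of the fibre over $V\oplus0$.
* For abelian $A$, the ring $\pi_*^AMU_A$ is concentrated in even degrees (Löffler, Comezaña; [M, Chapter XXVIII]).

Put $R_A=MU_A\wedge S^0_{(A)}$. An $R_A$-module is *free* if it is a finite sum of integer suspensions of $R_A$. It is *stably free* if it becomes free after adding a free module.

**Lemma 2.4.** *A map of stably free $R_A$-modules that vanishes on $\phi^A$ is null.*

*Proof.* By passing to matrix entries, it suffices to show that $\pi_*^AR_A\to\phi^AR_A$ is injective. This map inverts the Euler classes of the nontrivial characters $\chi$. Consider the cofibre sequence $S(\chi)_+\to S^0\to S^\chi$.

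If $\chi$ is onto the circle, then $S(\chi)=A/\ker\chi$. Evenness for $A$ and $\ker\chi$ shows that the Euler class is a non-zero-divisor. Otherwise $\chi$ has finite order, so its kernel contains no cotoral subgroup of $A$. Then $S^0_{(A)}\wedge S(\chi)_+=0$ and the Euler class is a unit. ∎

Call a finite $G$-spectrum $P$ *good* if $R_A\wedge\Phi^{L'}P$ is stably free for every $L\le G$. Good spectra are closed under finite sums, integer suspensions, smash products and duals.

**Proposition 2.5.**

1. *On good spectra, $b_{K,S}$ takes finitely generated free values, is strong symmetric monoidal, and commutes with base change to subtori of $S$.*
2. *Let $f:P\to Q$ be a map of good spectra with all $\phi^Kf=0$. Then its cofibre is good, all $b_{K,S}(f)$ vanish, and $f$ is a ghost. If $P=S^n$, then $f$ maps to zero in $\pi_n^G(MU_G\wedge Q)$.*
3. *Let $Z\subset\mathbb P(V)$ be a smooth, closed, $G$-invariant complex subvariety. The Thom space of any complex $G$-bundle $\xi$ on $Z$ is good.*

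*Proof.* (1) If $K$ is cotoral in $L$, the ring $\phi^{K/L'}R_A$ is nonzero. So $\dim\phi^KP$ equals the rank of the stably free module $R_A\wedge\Phi^{L'}P$. Taking $L=KS$ gives $\dim\phi^KP=\dim\phi^{KS}P$.

By the localisation theorem, the two sides of the spectral sequence
$$H^*(BS)\otimes\phi^KP\Rightarrow b_{K,S}(P)$$
therefore have the same rank. A first nonzero differential would lower the rank, so the sequence collapses. Thus $b_{K,S}(P)$ is free on lifts of a basis of $\phi^KP$, and all the assertions follow.

(2) By Lemma 2.4, each $R_A\wedge\Phi^{L'}f$ is null, so the cofibre and fibre of $f$ are good. The map from the fibre to $P$ is onto on $\phi^K$. It is then onto on $b_{K,S}$, by part (1) and Nakayama's lemma. So $b_{K,S}(f)=0$. Applying this to $f^\vee$ shows that $f$ is a ghost.

If $P=S^n$, the class of $f$ vanishes in $\pi_n^A(R_A\wedge\Phi^{L'}Q)$. By inflation it vanishes in $\pi_n^A\Psi^L(MU_G\wedge Q)$. Now apply Lemma 2.2.

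(3) Fix $L$. The $L'$-fixed points of the Thom space form the Thom space of $\xi^{L'}$ over the compact Kähler manifold $Z^{L'}$. The connected centre of $L$ maps onto $A^e$. A generic component of its Fubini–Study moment map is an $A$-invariant Morse–Bott function on $Z^{L'}$. The critical set is the $A^e$-fixed set, and the negative bundles are complex.

By equivariant Morse theory [W], the sublevel sets give a finite filtration of $\operatorname{Th}(\xi^{L'})$. Its quotients are wedges of Thom spaces of complex $A$-bundles of constant rank over compact manifolds $F$ on which $A^e$ acts trivially.

Every cotoral $B\le A$ has $BA^e=A$, so $F^B=F^A$. Hence $R_A\wedge F_+\simeq R_A\wedge F^A_+$, which is free since we work rationally. By the Thom isomorphism, each quotient becomes free after smashing with $R_A$.

On $A$-fixed points the Morse–Bott function is locally constant, so the filtration splits there. By Lemma 2.4 and induction, all attaching maps become null after smashing with $R_A$. ∎

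## 3. A weight grading on rational G-spectra

Let $\mathcal G$ be the symmetric monoidal $\infty$-category of $\mathbb Z$-graded objects of $D(\mathbb Q)$. We call the extra grading *weight*; it contributes no signs. Write $(m)$ for the weight shift, and $H_{n,m}$ for homology in degree $n$ and weight $m$. Summing over weights gives a symmetric monoidal functor $\mathcal G\to D(\mathbb Q)$.

Let $\mathcal V$ be the category of smooth quasi-projective complex varieties, not necessarily connected. We use the following result.

**Theorem (Cirici–Horel [CH, §§4–6]).** *Rational singular chains lift to a symmetric monoidal functor $h:\mathcal V\to\mathcal G$, with $H_{n,m}(hX)$ naturally dual to $\operatorname{Gr}^W_mH^n(X)$.*

Here $h$ is their functor to mixed Hodge complexes, followed by their equivalence with complexes of mixed Hodge structures and their rational monoidal splitting of the weight filtration.

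Let $\mathcal V_G$ be the category of smooth $G_{\mathbb C}$-varieties admitting an equivariant locally closed embedding in some $\mathbb P(V)$. For $X\in\mathcal V_G$, the fixed locus $X^K=X^{K_{\mathbb C}}$ is smooth. The orbit $O_K=G_{\mathbb C}/K_{\mathbb C}$ belongs to $\mathcal V_G$. By Mostow's decomposition $O_K\cong G\times_K i\mathfrak k^\perp$, it is $G$-homotopy equivalent to $G/K$.

A *$\mathcal G$-algebra* will mean a commutative $\mathcal G$-algebra in presentable $\infty$-categories. The category $\mathcal C$ is one, by summing over weights.

**Proposition 3.1.** *There are a $\mathcal G$-algebra $\mathcal D$, a symmetric monoidal functor $\mathsf M:\mathcal V_G\to\mathcal D$, and $\mathcal G$-algebra maps $u:\mathcal D\to\mathcal C$ and $e_K:\mathcal D\to\mathcal G$ with these properties.*

1. *We have $u\mathsf M(X)\simeq\Sigma^\infty X(\mathbb C)_+$ and $e_K\mathsf M(X)\simeq h(X^K)$. Summing the weights of $e_K$ gives the underlying spectrum of $\Phi^Ku$, symmetric monoidally.*
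2. *The objects $\mathbb S^V=\operatorname{cofib}(\mathsf M(V\smallsetminus0)\to\mathsf M(V))$ are invertible. The objects $\mathsf M(O_K)(m)$, tensored with inverses of such spheres, are compact generators. Compact objects are dualisable.*
3. *For compact $X$ and any $Y$, the functor $u$ induces an isomorphism*
$$\bigoplus_m[X(m),Y]\cong[uX,uY].\tag{2}$$
4. *The right adjoint $v$ of $u$ is conservative, preserves colimits, and satisfies $vuY\simeq\bigoplus_mY(m)$. The functor $u$ is conservative, is faithful on homotopy categories, and preserves and reflects compactness.*

*Proof.* First, a formal observation. Suppose a $\mathcal G$-algebra map $u$ trivialises the weight shift, carries compact generators to compact generators, and satisfies equation (2). Then it has the properties in part 4. Indeed, the formula for $vu$ can be tested on compact objects. It makes $[X,Y]$ a natural retract of $[uX,uY]$ for all $X$, which gives the remaining claims about $u$.

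*The unstable category.* Let $\mathcal U=\operatorname{Fun}(\mathrm{Orb}_G^{op},D(\mathbb Q))$, with the pointwise tensor product. Using trivial actions $\mathcal V\to\mathcal V_G$ and the functor $h$, form the pushout of presentably symmetric monoidal $\infty$-categories
$$\mathcal W=\operatorname{PSh}(\mathcal V_G)\otimes_{\operatorname{PSh}(\mathcal V)}\mathcal G .$$
Let $\mathsf M(X)$ be the image of the presheaf represented by $X$.

The functor $X\mapsto(G/K\mapsto C_*(X(\mathbb C)^K))$ induces a $\mathcal G$-algebra map $u:\mathcal W\to\mathcal U$. The functor $X\mapsto h(X^K)$ induces $e_K:\mathcal W\to\mathcal G$. By the universal property, $(uY)(G/K)$ is $e_KY$ with its weights summed.

The functor $O_K\times-:\mathcal V\to\mathcal V_G$ is left adjoint to $(-)^K$. Both functors, and the unit and counit, commute with products by objects of $\mathcal V$. This adjunction of $\mathcal V$-modules is preserved by passage to presheaves and by base change. Hence
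$$[\mathsf M(O_K)\otimes E,Y]\cong[E,e_KY]\qquad(E\in\mathcal G),\tag{3}$$
by evaluation at the identity coset.

Let $\mathcal U^{gr}$ be the localisation of $\mathcal W$ at the maps inverted by every $e_K$. The $e_K$ preserve colimits and tensor products, so this is an accessible symmetric monoidal localisation. The functors $u$ and $e_K$ descend to it, and equation (3) persists. The $e_K$ are now jointly conservative, so the $\mathsf M(O_K)(m)$ are compact generators.

The object $u\mathsf M(O_K)$ corepresents evaluation at $G/K$, again by the identity coset. So equation (3) gives equation (2) for $X=\mathsf M(O_K)$, and hence for all compact $X$. The formal observation therefore applies to $u:\mathcal U^{gr}\to\mathcal U$.

*Stabilisation.* Since $u$ reflects compactness, each $\mathbb S^V$ is compact, and compact objects are closed under tensor products. Since $u$ is faithful, the cyclic permutation of $(\mathbb S^V)^{\otimes3}$ is homotopic to the identity, as it is in topology.

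Let $\mathcal D$ be obtained by tensor-inverting the $\mathbb S^V$ for all complex representations $V$. By [R, Corollary 2.22] and [H, §6.1], it is compactly generated by the desuspensions of the compact generators, and maps between these are computed by stabilising.

The same inversion applied to $\mathcal U$ gives $\mathcal C$ [GM, Appendix C]. So $u$ extends, and equation (2) passes to the colimit. Each $e_K\mathbb S^V$ is invertible, so $e_K$ extends too, and part 1 follows from the universal property. The formal observation gives part 4.

Finally, let $X$ be compact. Testing on generators with equation (2) gives $u\underline{\operatorname{Hom}}(X,Y)\simeq\underline{\operatorname{Hom}}(uX,uY)$. Since $uX$ is dualisable and $u$ is conservative, $X$ is dualisable. ∎

For $Y\in\mathcal D$, the groups
$$\pi_*^G(uY)=\bigoplus_{n,m}[\Sigma^n\mathbf 1(m),Y],\qquad\phi^K(uY)=\bigoplus_{n,m}H_{n,m}(e_KY)$$
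are now bigraded, and the natural map between them preserves the bigrading. We call $n-m$ the *Chow degree*. Put $\sigma=\Sigma\mathbf 1(1)$.

## 4. Pure objects

Call a compact object $P\in\mathcal D$ *pure* if $uP$ is good and every $\phi^K(uP)$ lies in Chow degree zero. Let $\mathcal P$ be the full subcategory of pure objects.

The category $\mathcal P$ contains $\sigma^{\pm1}$ and is closed under tensor products and duals. It is also closed under extensions: a map $P''\to\Sigma P'$ vanishes on every $\phi^K$ for degree reasons, so Proposition 2.5(2) applies.

For $X\in\mathcal V_G$ and a closed invariant subvariety $Z$, put
$$\mathsf M_Z(X)=\operatorname{cofib}(\mathsf M(X\smallsetminus Z)\to\mathsf M(X)).$$

**Lemma 4.1.** *If $Z$ is smooth and projective, then $\mathsf M_Z(X)$ is pure. In general, $\mathsf M_Z(X)$ is a finite iterated extension of objects $\Sigma^{-i}P$ with $i\ge0$ and $P\in\mathcal P$. Consequently $\mathcal P$ generates $\mathcal D$.*

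*Proof.* For smooth projective $Z$, the spectrum $u\mathsf M_Z(X)$ is the Thom space of the normal bundle. It is finite and good by Proposition 2.5(3). By the Gysin isomorphism, $H^n(X^K,X^K\smallsetminus Z^K)$ is pure of weight $n$ [De]. This proves the first claim.

For the second, induct on $\dim Z$. For closed invariant $B\subset Z$ there is a cofibre sequence
$$\mathsf M_{Z\smallsetminus B}(X\smallsetminus B)\to\mathsf M_Z(X)\to\mathsf M_B(X).$$
So we may assume that $Z$ is smooth and equidimensional. Replacing $X$ by an invariant open neighbourhood of $Z$ does not change $\mathsf M_Z(X)$, as we can check after applying $u$.

Take the closure of $X$ in $\mathbb P(V)$ and apply canonical, hence equivariant, resolution and embedded resolution [BM]. This gives a smooth projective $\bar X\in\mathcal V_G$ that contains a neighbourhood of $Z$ in $X$ as an open subset, and in which the closure $\bar Z$ is smooth. Then $\mathsf M_Z(X)$ is the fibre of
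$$\mathsf M_{\bar Z}(\bar X)\to\mathsf M_{\bar Z\smallsetminus Z}(\bar X).$$
The source is pure and induction applies to the target.

The last claim follows from Proposition 3.1(2), since $\mathbb S^V=\mathsf M_0(V)$ and $\mathsf M(X)=\mathsf M_X(X)$. ∎

A *conflation* is a cofibre sequence $P'\to P\to P''$ of pure objects. Its second map is a *deflation*.

**Proposition 4.2.** *Let $P,Q\in\mathcal P$ and $x:P\to\Sigma^sQ$, with $s\ne0$. Then $x$ is killed by precomposition with a deflation. If $s<0$ or $s>r$, then $x=0$.*

*Proof.* The finite stages of $MU_G$, with their units, lift to maps
$$\eta:\mathbf 1\to U=(\mathbb S^V)^{-1}\otimes\mathsf M_{\operatorname{Gr}}(\gamma).$$
The object $U$ is pure by Lemma 4.1. Thom classes show that $\eta$ is injective on each $\phi^K$ and that each $R_A\wedge\Phi^{L'}u\eta$ has a retraction. So the cofibre $C$ of $\eta$ is pure.

Regard $x$ as a map $\mathbf 1\to\Sigma^sQ_0$, where $Q_0=P^\vee\otimes Q$. It vanishes on every $\phi^K$ for degree reasons. By Proposition 2.5(2) and faithfulness of $u$, it becomes zero in $\Sigma^sU\otimes Q_0$ for some $U$. Equivalently, the deflation $U^\vee\otimes P\to P$ kills $x$.

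It also follows that $x$ factors as
$$\mathbf 1\to\Sigma^{s-1}C\otimes Q_0\to\Sigma^sQ_0 .$$
The second map becomes a ghost after applying $u$, by Proposition 2.5(2). If $s<0$ or $s>r$, none of $s,s-1,\dots,s-r$ is zero, so we can perform this step $r+1$ times. Lemma 2.3 gives $ux=0$, so $x=0$. ∎

## 5. The model: proof of (A) and (B)

By Proposition 4.2, the mapping spaces of $\mathcal P$ are discrete. Being closed under extensions, $\mathcal P$ is therefore an ordinary exact category with the conflations above.

**Definition.** $\mathcal A(G)$ is the category of left exact additive functors $\mathcal P^{op}\to\mathrm{Ab}$.

We recall the properties of this Gabriel–Quillen construction [Bü, Appendix A]. The category $\mathcal A$ is Grothendieck. Sheafification of additive presheaves is exact, and kills exactly those presheaves in which every element is killed by a deflation. The Yoneda functor $\mathcal P\to\mathcal A$ is exact and fully faithful, and its image consists of finitely presented generators. An exact functor from $\mathcal P$ to a Grothendieck category extends uniquely to a colimit-preserving functor on $\mathcal A$.

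Tensoring with a pure object preserves conflations. So Day convolution descends to a closed symmetric monoidal structure on $\mathcal A$ extending that of $\mathcal P$. The objects of $\mathcal G$ in Chow degree zero are graded vector spaces, and they supply the grading.

Pure objects are dualisable in $\mathcal A$, so dualisable objects generate. Every dualisable object is flat and finitely presented. In particular, they form a set up to isomorphism.

**Lemma 5.1.** *$\operatorname{Ch}(\mathcal A)$ has a model structure with the properties listed in (A).*

*Proof.* We follow [B1]. Let $I$ be the stated set of generating cofibrations. If $f$ has the right lifting property for $I$, then $\operatorname{Hom}(P,f)$ is a quasi-isomorphism for all $P\in\mathcal P$. Since sheafification is exact, $f$ is a quasi-isomorphism. The $I$-cofibrations are degreewise split monomorphisms. Smith's theorem [Be, 1.7 and 3.13] now gives the model structure.

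A cofibrant complex $C$ is a retract of a complex built from shifts of dualisable objects, so $C\otimes-$ preserves quasi-isomorphisms. Suppose $C$ is also acyclic. For any complex $X$ with cofibrant replacement $X'$, we get $C\otimes X\simeq C\otimes X'\simeq0$.

Thus $j\otimes X$ is a monic quasi-isomorphism for every acyclic cofibration $j$. This gives the monoid axiom. Since dualisable objects are closed under tensor products, it also gives the pushout-product axiom. The unit is cofibrant. ∎

**Proposition 5.2.** *There is a symmetric monoidal equivalence $\mathcal D\simeq D(\mathcal A)$ extending the identity of $\mathcal P$. Under it, $H_0Y$ is the sheafification of $P\mapsto[P,Y]$.*

*Proof.* Let $\mathcal B$ be the category of additive functors $\mathcal P^{op}\to\mathrm{Sp}$, which is the derived category of additive presheaves. By the universal property of Day convolution, the two embeddings of $\mathcal P$ extend to symmetric monoidal left adjoints
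$$\lambda:\mathcal B\to\mathcal D,\qquad a:\mathcal B\to D(\mathcal A).$$
The functor $a$ is sheafification, and is a Bousfield localisation. The right adjoint $\rho$ of $\lambda$ preserves colimits, since pure objects are compact.

By Proposition 4.2, the unit induces an equivalence $a\to a\rho\lambda$ on representable objects. It is therefore an equivalence on all objects.

Next we show that $a\rho$ is conservative. Suppose $a\rho Y=0$. Any map $P\to\Sigma^nY$ is killed by a deflation, so it factors through $P\to\Sigma P_1$ with $P_1$ pure. Repeating, it factors through a map $P\to\Sigma^{r+1}P_{r+1}$, which is zero by Proposition 4.2. Since $\mathcal P$ generates, $Y=0$.

The triangle identity now shows that $a\rho$ inverts the counit $\lambda\rho\to\mathrm{id}$, so the counit is an equivalence. Thus $\lambda$ and $a$ are symmetric monoidal localisations with the same kernel. The resulting equivalence is $a\rho$. ∎

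**Proof of (A).** The complex $\Sigma^{-1}\sigma=\mathbf 1(1)$ is invertible with trivial symmetry. So
$$\Lambda=\bigoplus_{m\in\mathbb Z}(\Sigma^{-1}\sigma)^{\otimes m}$$
is a commutative algebra in $\operatorname{Ch}(\mathcal A)$. A $\Lambda$-module $X$ is determined by $X_0$ and the differential $X_0\to X_{-1}\cong\sigma\otimes X_0$. This identifies $\Lambda$-modules with $d\mathcal A$ as symmetric monoidal categories. Lemma 5.1 and [SS, Theorem 4.1] give (A). ∎

**Proof of (B).** Consider the two symmetric monoidal functors $u$ and $\Lambda\otimes-$ out of $\mathcal D\simeq D(\mathcal A)$. Each has a conservative, colimit-preserving right adjoint. Each satisfies the projection formula, because dualisable objects generate $\mathcal D$. By [MNN, Proposition 5.29], their targets are symmetric monoidally equivalent to modules in $\mathcal D$ over $v\mathbf 1$ and over $\Lambda$, respectively.

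Each of these algebras has an invertible element $t$, defined on $\mathbf 1(1)$, whose powers identify it with $\bigoplus_m\mathbf 1(m)$. In characteristic zero, the free commutative algebra on $\mathbf 1(1)$ is $\bigoplus_{m\ge0}\mathbf 1(m)$. So both algebras are this free algebra with its generator inverted, and they are equivalent. ∎

Under this equivalence, $\pi X=H_0(vX)$ is the sheafification of $P\mapsto[uP,X]$. For $M\in\mathcal A$, the spectrum $uM$ corresponds to $M$ with zero differential, and $\pi uM=M$.

**Lemma 5.3.** *Let $k$ be a homological functor to a Grothendieck category, defined either on finite spectra, or on $\mathcal C$ and preserving sums. Suppose $ku$ is exact on $\mathcal P$, with extension $F$ to $\mathcal A$. If $F$ preserves monomorphisms into sums of pure objects, then $F$ is exact and $F\pi\cong k$.*

*Proof.* Given $M'\subset M$, write $M=P/Z$ and $M'=Z'/Z$, with $P$ a sum of pure objects. Then $FZ\subset FZ'\subset FP$, so $FM'\to FM$ is injective. Thus $F$ is exact.

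Evaluation gives a natural map of homological functors
$$F\pi X=\int^{P\in\mathcal P}[uP,X]\otimes k(uP)\longrightarrow kX .$$
It is an isomorphism for $X=uP$, because $\pi uP=P$. These objects are compact generators and are closed under integer suspensions. So it is always an isomorphism. ∎

## 6. Stalks: proof of (C)

**Lemma 6.1.** *For $M\in\mathcal A$, the group $\phi^K(uM)$ lies in Chow degrees at most $w_K$.*

*Proof.* Let $V$ be a complex $K$-representation with $V^K=0$, and put
$$Y=\mathsf M_{O_K}(G_{\mathbb C}\times_{K_{\mathbb C}}V),$$
so that $uY=G_+\wedge_KS^V$. By Lemma 4.1 and flatness of pure objects, $Y\otimes M\in D(\mathcal A)$ has no homology in positive degrees. So $\pi_*^Gu(Y\otimes M)$ lies in Chow degrees at most zero.

We have $e_KY=h(O_K^K)$. Here $O_K^K$ is the linear algebraic group $N_{G_{\mathbb C}}(K_{\mathbb C})/K_{\mathbb C}$, which is homotopy equivalent to $W=W_GK$. The cohomology of its identity component is exterior on $w_K$ generators, and a generator of degree $2d-1$ has weight $2d$ [De, III, 9.1.5]. So the top homology class of $W^e$ has Chow degree $-w_K$.

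Consider the bigraded map
$$\pi_*^Gu(Y\otimes M)\to H_*(W)\otimes\phi^K(uM)\to H_{\rm top}(W^e)\otimes\phi^K(uM).$$
The Wirthmüller isomorphism is restriction to $K$ followed by collapse onto a neighbourhood of the identity coset [S, Theorem 3.2.15]. It therefore identifies this map with
$$\pi_*^K(S^V\wedge S^{\mathfrak g/\mathfrak k}\wedge uM)\to\phi^K(S^{\mathfrak g/\mathfrak k}\wedge uM).$$
Every element of the target is in the image for large $V$. So a nonzero class in $\phi^K(uM)$ of Chow degree $j$ must have $j-w_K\le0$. ∎

By Proposition 2.5, $b_{K,S}u$ is exact and symmetric monoidal on $\mathcal P$. Let $\beta_{K,S}$ be its colimit-preserving symmetric monoidal extension to $\mathcal A$, and put $\beta_K=\beta_{K,T_K}$. The isomorphism (1) extends to these functors.

**Proof of (C).** Let $P_\bullet\to M$ be any resolution by sums of pure objects. Filtering $P_\bullet$ by degree shows that $H_j(\beta_{K,1}P_\bullet)$ is the Chow degree $j$ part of $\phi^K(uM)$.

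Fix $K$ and put $T=T_K$. We claim that, for each subtorus $S\le T$,
$$H_j(\beta_{K,S}P_\bullet)=0\quad\text{for }j>\dim T/S.\tag{4}$$

Induct on $\dim S$, and let $j>\dim T/S$. A nonzero class $c\in H^2(BS)$ vanishes on a subtorus $S_c$ of codimension one. By Proposition 2.5(1), multiplication by $c$ on $\beta_{K,S}P_\bullet$ is injective with cokernel $\beta_{K,S_c}P_\bullet$. By induction, this cokernel has $H_{j+1}=0$. So $c$ acts injectively on $H_j(\beta_{K,S}P_\bullet)$.

This group therefore embeds in its localisation at all such $c$. By (1), the localisation is
$$\mathcal E^{-1}H^*(BS)\otimes H_j(\beta_{KS,1}P_\bullet).$$
Since $T$ is a maximal torus of $C_G(KS)$, we have $w_{KS}\le\dim T/S$. So the localisation vanishes by Lemma 6.1. This proves (4), including the case $S=1$.

Take $S=T$. Then $\beta_KP_\bullet$ is a free resolution of $\beta_KM$. Applied to $M=P/Z$, with $P$ a sum of pure objects, this shows that $\beta_KZ\to\beta_KP$ is injective. By Lemma 5.3, $\beta_K$ is exact and $\beta_K\pi\cong b_K$.

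If $\beta_KM=0$, then $\beta_KP_\bullet$ is contractible, and so is its base change $\beta_{K,1}P_\bullet$. Hence
$$\beta_KM=0\implies\phi^K(uM)=0.\tag{5}$$
So the exact functors $\beta_K$ jointly detect zero objects, and are jointly faithful. ∎

## 7. Injective dimension: proof of (D)

**Lemma 7.1.** *$\mathcal A$ is locally coherent. Every finitely presented object has a finite resolution by dualisable objects, and so is compact in $\mathcal D$.*

*Proof.* For coherence, it suffices to show that the kernel $Z$ of a map $P\to Q$ of pure objects is finitely generated. We show by induction on $H$ that some finitely generated $Z'\subset Z$ has $\beta_KZ'=\beta_KZ$ for all $K\le H$.

Since $H^*(BT_H)$ is Noetherian, some map $P'\to Z$ with $P'$ pure is onto after applying $\beta_H$. Apply Lemma 2.1 to $uP'\to uP\to uQ$. The map $P'\to Z$ is then onto after $\beta_K$ for all $K\le H$, except those subconjugate to finitely many proper subgroups $H_i$. Add to its image the subobjects given by induction for the $H_i$. The case $H=G$ gives $Z'=Z$.

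A finitely presented object now has a resolution by pure objects. Let $Z$ be its $r$th syzygy. By Hilbert's syzygy theorem, every $\beta_KZ$ is finitely generated and free.

Using a presentation of $Z$ by pure objects, we see that $\beta_K$ commutes with the internal Hom out of $Z$. So $\underline{\operatorname{Hom}}(Z,\mathbf 1)\otimes M\to\underline{\operatorname{Hom}}(Z,M)$ is an isomorphism for all $M$, and $Z$ is dualisable.

Dualisable objects are cofibrant, so they remain dualisable in $\mathcal D$. They are compact there because the unit is compact. ∎

**Lemma 7.2.** *Let $N$ be finitely presented. Then $\operatorname{Ext}^s(N,-)=0$ for $s>r$. The same holds for $s=r$ if $\beta_KN=0$ whenever $w_K=r$.*

*Proof.* By compactness of $N$, we may assume the second argument is finitely presented. Resolve it by dualisable objects $Q$ and replace $N$ by $N\otimes Q^\vee$. This reduces the problem to showing that any $x:N\to\Sigma^s\mathbf 1$ vanishes.

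Consider a map $N\to\Sigma^jM$, with $j\geq1$ and $M$ finitely presented. It is killed by embedding $M$ in an injective. By compactness, it is killed by an embedding $M\subset M'$ with $M'$ finitely presented. So it factors through a suspension of the connecting map $\delta:M'/M\to\Sigma M$.

By (C), $b_K(u\delta)=0$ for all $K$. Repeating this step shows that $(ux)^\vee:S^{-s}\to(uN)^\vee$ is a composite of $s$ ghosts. It vanishes by Lemma 2.3, using (5) in the case $s=r$. Hence $x=0$. ∎

**Lemma 7.3.** *Let $N_0\to N_1\to\cdots$ be epimorphisms of finitely presented objects. For large $i$, the maps $\beta_KN_i\to\beta_KN_{i+1}$ are isomorphisms simultaneously for all $K$ with $w_K=r$.*

*Proof.* If $w_K=r$, then $T_K$ is a maximal torus of $G$, and $K$ is cotoral in $KT_K$. This is an open subgroup of $C_G(T_K)$, so there are finitely many possibilities for it up to conjugacy. It therefore suffices to prove simultaneous stabilisation for all $K$ cotoral in a given subgroup $L$. We induct on $L$.

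By the Noetherian property, choose $i$ so that $\beta_LN_j$ is constant for $j\ge i$. Apply Lemma 2.1 to $uN_i$ and $L$, obtaining proper subgroups $L_1,\dots,L_n$.

Suppose $K$ is subconjugate to some $L_t$. Being normal in $L$, it lies in $L_t$, and it is cotoral in the open subgroup $KL_t^e$ of $L_t$. There are finitely many such open subgroups, so induction handles all these $K$.

For the remaining $K$, we may take $T_K=T_L=T$, and we have $\beta_KN_i\cong\beta_LN_i$. Let $S\le T$ be the connected centre of $L$, so that $KS=L$. Let $\mathcal E$ be generated by the classes in $H^2(BT)$ that restrict nontrivially to $S$.

The module $\beta_LN_i=b_L(uN_i)$ is extended from $H^*(B(T/S))$. So $\mathcal E$ acts injectively on it, and hence on $\beta_KN_i$. By (1), the surjection $\beta_KN_i\to\beta_KN_j$ becomes an isomorphism after inverting $\mathcal E$. It is therefore an isomorphism. ∎

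**Proof of (D).** *Upper bound.* By Baer's criterion, it suffices to show that $\operatorname{Ext}^{r+1}(P/Z,M)=0$ for all $P\in\mathcal P$, all $Z\subset P$ and all $M$.

There are countably many conjugacy classes of subgroups, and each $\beta_KZ$ is finitely generated. So $Z$ is the union of an increasing sequence of finitely generated subobjects $Z_i$. Put $N_i=P/Z_i$. The Milnor sequence and Lemma 7.2 give
$$\operatorname{Ext}^{r+1}(P/Z,M)\cong{\lim_i}^1\operatorname{Ext}^r(N_i,M).$$
The objects $Z_{i+1}/Z_i$ are finitely presented. By Lemmas 7.2 and 7.3, $\operatorname{Ext}^r(Z_{i+1}/Z_i,M)=0$ for large $i$. So the tower is eventually surjective and its $\lim^1$ vanishes.

*The spectral sequence.* If $J$ is injective, exactness of $\operatorname{Hom}(-,J)$ gives $[X,uJ]\cong\operatorname{Hom}(\pi X,J)$. An injective resolution of $\pi Y$ is therefore realised by an Adams tower. For a finite resolution the tower terminates, because $\pi$ detects zero objects. This gives the spectral sequence. It also shows that, if the injective dimension is $d$, any composite of $d+1$ maps killed by $\pi$ is zero.

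*Lower bound.* The graded endomorphism ring of $X=(G_+)^\vee$ contains $H_*(G^e)$, an exterior algebra on $r$ generators of odd degree. We have $b_K(X)=0$ for $K\ne1$, while $b_1(X)=H^*(G/T_1)$ lies in even degrees. By (C), $\pi$ kills each generator. Their product is nonzero, so $d\ge r$. ∎

## 8. Tori: proof of (E)

Let $G$ be a torus and $\mathcal A_{st}$ the standard model. An object of $\mathcal A_{st}$ consists of a module over $\prod_{H^e=K}H^*(B(G/H))$ for each connected $K$, together with gluing isomorphisms. Kernels, colimits and tensor products are formed componentwise. We use two facts from the construction of Greenlees's Adams spectral sequence [G1, G2].

* There is a sum-preserving homology theory $\pi^{st}:\mathcal C\to\mathcal A_{st}$. Its $K$-component is $\pi_*^{G/K}(F(E\mathcal F_+,S^0)\wedge\Phi^KX)$, where $\mathcal F$ is the family of finite subgroups of $G/K$. In particular it is lax symmetric monoidal. For finite $X$, this component is $\prod_{H^e=K}\pi_*(\Phi^HX)^{hG/H}$.
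* Every object embeds in some $\pi^{st}I$, where the spectrum $I$ satisfies $[X,I]\cong\operatorname{Hom}(\pi^{st}X,\pi^{st}I)$ for all $X$. Call such spectra *injective*.

For finite $X$, the module $b_H(X)$ is the faithfully flat base change of $\pi_*(\Phi^HX)^{hG/H}$ to $H^*(BG)$. For $X=uP$ with $P$ pure, these modules are finitely generated and free. Only finitely many graded ranks occur, by Lemma 2.1 and induction. So $\pi^{st}u$ is exact and strong symmetric monoidal on $\mathcal P$. Let $F:\mathcal A\to\mathcal A_{st}$ be its colimit-preserving symmetric monoidal extension. It preserves the grading.

By (C) and exactness of products of modules, $F$ preserves exact sequences $P_2\to P_1\to P_0$ of pure objects. By coherence, it preserves the inclusion of any finitely generated subobject of a pure object. Taking filtered colimits, it preserves all monomorphisms into sums of pure objects. So Lemma 5.3 shows that $F$ is exact and $F\pi\cong\pi^{st}$.

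Each $\beta_H$ is obtained from the $H^e$-component of $F$ by extension of scalars. Hence $F$ is faithful.

For $M\in\mathcal A$ and an injective spectrum $I$, consider
$$[uM,I]\to\operatorname{Hom}(M,\pi I)\to\operatorname{Hom}(FM,F\pi I).$$
The composite is bijective and the second map is injective, so the second map is bijective.

It follows that, for any $N\in\mathcal A$, an embedding $FN\subset\pi^{st}I^0$ lifts to an embedding $N\subset\pi I^0$. Repeating with the cokernel gives an exact sequence $0\to N\to\pi I^0\to\pi I^1$. Applying $\operatorname{Hom}(M,-)$ shows that $F$ is fully faithful.

Finally, every object of $\mathcal A_{st}$ is the kernel of a map $F\pi I^0\to F\pi I^1$. Since $F$ is full and exact, it is essentially surjective. This proves (E) and completes the proof of the Theorem. ∎
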